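\documentclass[cmp]{svjour}
\usepackage{amsmath,amssymb}

\begin{document}

\title{$P(\phi)_2$ Quantum Field Theories and Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that a $P(\phi)_2$ theory with a single phase and a mass gap $m$ describes particles at any strength of the coupling: its mass spectrum below $2m$ is discrete, and its scattering states are complete below energy $3m$. The proof also establishes the split property for wedges in massive $P(\phi)_2$ theories.
\end{abstract}

\section{Introduction}

Let $m_0>0$, and let $P$ be a real polynomial that is bounded below. The $P(\phi)_2$ theory on the line has the formal Hamiltonian
\begin{equation}
H=\int :\!\tfrac12\big(\pi^2+(\partial_x\phi)^2+m_0^2\phi^2\big)+P(\phi)\!:\,dx-\text{const}.
\end{equation}
Constructive field theory turns this expression into an operator on a Hilbert space $\mathcal H$, with a vacuum $\Omega$, a momentum operator $\mathsf P$, and a mass operator
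\begin{equation}
M=(H^2-\mathsf P^2)^{1/2}.
\end{equation}

Suppose that the bottom $m$ of the spectrum of $H$ on $\Omega^\perp$ is positive. It does not follow from the axioms that there is a particle of mass $m$, because the spectrum of $M$ could be continuous from $m$ upward. The question of when a field theory describes particles goes back to Haag and Swieca \cite{HS}.

For weakly coupled $P(\phi)_2$ it was answered by Glimm, Jaffe and Spencer \cite{GJS}. Completeness of scattering states at weak coupling was then proved in the two-body region by Spencer and Zirilli \cite{SZ}, and in the three-body region by Combescure and Dunlop \cite{CD}. These proofs need convergent expansions. Without expansions, correlation inequalities give a pole in the $\phi^4_2$ propagator for almost every value of the mass in the symmetric phase (see \cite{GJ2} and Chapter 17 of \cite{GJ}). They do not separate this pole from the rest of the spectrum. As far as we know, an isolated mass shell in the whole single-phase region has been an open problem. The closest lattice result is the Ornstein--Zernike theory of \cite{CIV}.

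Our aim is to solve this problem. We prove the following.
\begin{itemize}
\item[(1)] A $P(\phi)_2$ vacuum with a mass gap has the split property for wedges, with finite entanglement entropy across the cut (Theorem \ref{split}).
\item[(2)] If moreover the theory has a single phase, the spectrum of $M$ in $(0,2m)$ consists of isolated eigenvalues of finite multiplicity, and $m$ is one of them. Below energy $3m$ the theory is asymptotically complete (Theorem \ref{main}).
\end{itemize}
For $P=\lambda\phi^4+\mu\phi^2-h\phi$ the hypotheses are known whenever $h\ne0$, and also for $h=0$ and every $\mu$ above the critical value. In these cases the results are unconditional. We prove nothing about completeness above $3m$.

The paper is arranged as follows.

Section \ref{prelim} lists the known properties of the model that we use.

Section \ref{line} has a parallel in the starting point of Pickrell's proof of Segal's axioms \cite{Pi}. His state space is the space of half-densities of a Gaussian measure class. That class depends only on a principal symbol, and not on $P$ or $m_0$, and products of classes give tensor products. This is what allows him to cut and sew. We use a smooth cutting of the line, which leaves the principal symbol unchanged. The result refines the locally Fock property of Glimm and Jaffe \cite{GJ1}, and presents the continuum theory exactly as a chain.

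Section \ref{ent} proves (1). The split property for wedges is the standing hypothesis of M\"uger's analysis of massive theories \cite{Mu}. It is known for free fields and for certain integrable models \cite{Le}. For chains with finite-dimensional sites, the entropy bound is due to Hastings \cite{Ha} and the split property to Matsui \cite{Ma}. Our argument uses the decoupling strategy of Brand\~ao and Horodecki \cite{BH} and Cho \cite{Cho}.

Section \ref{FK} shows that, when there is a single phase, a state of bounded energy looks like the vacuum at most places.

Section \ref{sew} proves (2). We cut two copies of the line and sew them back crosswise. The resulting operator replaces the partition of unity on Fock space that Derezi\'nski and G\'erard used for the model with a space cutoff \cite{DG}. Such flips appear in \cite{DL}, and in Schlingemann's construction of kinks \cite{Sch}. The main new point is a compactness property that comes from the modular operator of a half-line. The last step follows Enss \cite{En} and the two-particle analysis of Dybalski and G\'erard \cite{DyG}. What we add there is that particle detectors cannot all fail to respond.

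\section{Preliminaries}\label{prelim}

We write $U(t,x)=e^{i(tH-x\mathsf P)}$, $\alpha_t=\mathrm{Ad}\,U(t,0)$, $\tau_x=\mathrm{Ad}\,U(0,x)$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$. The spectral projection of $H$ for $[0,E]$ is $\Pi_E$, and $\mathcal D=\bigcup_E\Pi_E\mathcal H$. Test functions are real. Only the following properties of the infinite volume theory will be used.

\begin{itemize}
\item[(P1)] $\mathcal H$ is separable, $H\ge|\mathsf P|$, and $\ker H=\mathbb C\Omega$.

\item[(P2)] The time zero fields $\phi(f),\pi(f)$, $f\in C_c^\infty(\mathbb R)$, are essentially self-adjoint on $\mathcal D$. Their exponentials form an irreducible, translation covariant Weyl system, strongly continuous in $f$. Let $\mathcal M(I)$ be the von Neumann algebra generated by those with $f$ supported in the open interval $I$. Then
\begin{equation}
\alpha_t\,\mathcal M(a,b)\subset\mathcal M(a-|t|,b+|t|).
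\end{equation}

\item[(P3)] Put $j=m_0^2\phi\,+:\!P'(\phi)\!:$. As forms on $\mathcal D$,
\begin{equation}
i[H,\phi(f)]=\pi(f),\qquad i[H,\pi(f)]=\phi(f'')-j(f).
\end{equation}
For $f$ supported in a fixed bounded interval,
\begin{equation}\label{Hbound}
\pm\phi(f),\ \pm\phi(f'),\ \pm j(f)\ \le\ C\|f\|_\infty(H+1).
\end{equation}

\item[(P4)] The theory is the Osterwalder--Schrader reconstruction of a Euclidean invariant probability measure $\nu$ on $\mathcal D'(\mathbb R^2)$, with sharp time fields $\phi(t,f)$. The measure satisfies the FKG inequality: increasing functions of $\phi$ are positively correlated.
\end{itemize}

For (P2) and (P3) see \cite{GJ1,Ro,Sp} and Chapter 19 of \cite{GJ}. For (P1) and (P4), and for the independence of boundary conditions when the pressure is differentiable, see \cite{GRS1,Si1,FS}. Pure phases in the two-phase region are treated in \cite{Fr,FS}.

\subsection{Massive theories with a single phase}

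\begin{definition}\label{def}
The theory is \emph{massive} if $m=\inf\mathrm{spec}(H|_{\Omega^\perp})>0$. It has a \emph{single phase} if there is an increasing function $\gamma(s)=o(s)$, $s\downarrow0$, such that
\begin{equation}\label{single}
\nu\big(e^{\phi(g)-\nu(\phi(g))}\big)\le\exp\big(|\mathrm{supp}\,g|\ \gamma(\|g\|_\infty)\big)
\end{equation}
for all bounded $g$ of compact support in $\mathbb R^2$.
\end{definition}

\begin{remark}\label{examples}
(a) Let $p(s)$ be the pressure of $P(\phi)-s\phi$. The chessboard estimate \cite{FS} gives
\[
\nu(e^{\phi(g)})\le\exp\int\big(p(g(z))-p(0)\big)dz .
\]
So (\ref{single}) holds if $p$ is differentiable at $0$, which is the usual meaning of a single phase.

(b) Let $P=\lambda\phi^4+\mu\phi^2-h\phi$ with $\lambda>0$. For $h\neq0$ the pressure is analytic by the Lee--Yang theorem \cite{Si1}, and the theory is massive by \cite{GRS2}. For $h=0$, let $\mu_c$ be the infimum of the $\mu$ for which the two-point function decays exponentially \cite{GJ}. For $\mu>\mu_c$ the theory is massive \cite{Si2}. The susceptibility is then finite, so $p$ is differentiable at $0$ by the GHS inequality.
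\end{remark}

From now on the theory is massive. We need two general theorems.

The first is Fredenhagen's cluster theorem \cite{Fre}: if $A,B$ are bounded and $[\alpha_t(A),B]=0$ for $|t|<d$, then
\begin{equation}\label{cluster}
|\omega(AB)-\omega(A)\omega(B)|\le e^{-md}\|A\|\|B\|.
\end{equation}

The second concerns half-lines. By the Reeh--Schlieder argument, $\Omega$ is cyclic and separating for $\mathcal M(y,\infty)$. Let $\Delta_y$ be the modular operator. By (P2), translations by $(t,x)$ with $x\ge|t|$ map $\mathcal M(0,\infty)$ into itself. Borchers' theorem \cite{Bo} then says that conjugation by $\Delta_0^{is}$ acts on the translations as a Lorentz boost of rapidity $\pm2\pi s$.

In particular $M\ge m$ on $\Omega^\perp$, and $m$ lies in the spectrum of $M$. The Stone--von Neumann theorem, applied to $\log\Delta_0$ and $\theta=\mathrm{artanh}(\mathsf P/H)$, gives
\begin{equation}\label{rapidity}
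\begin{gathered}
\Omega^\perp=L^2(\mathbb R,d\theta)\otimes\mathcal G,\qquad \log\Delta_0=\pm2\pi i\,\partial_\theta,\\
H=M\cosh\theta,\qquad \mathsf P=M\sinh\theta ,
\end{gathered}
\end{equation}
with $M$ acting on $\mathcal G$. Multiplicities of masses are counted in $\mathcal G$.

\section{The Hilbert Space of the Line}\label{line}

Fix $0<\epsilon<\frac12$. Choose $\beta\in C_c^\infty(-\epsilon,1+\epsilon)$ with $\beta=1$ on $[\epsilon,1-\epsilon]$, $\beta(1-x)=\beta(x)$, and $\beta(x)^2+\beta(-x)^2=1$ for $|x|\le\epsilon$. Set
\begin{equation}
e_k(x)=\sqrt2\,\beta(x)\sin\kappa_kx,\qquad \kappa_k=\pi(k+\tfrac12),\qquad k\ge0 .
\end{equation}
The functions $e_k(\cdot-l)$, $k\geq0$, $l\in\mathbb Z$, form an orthonormal basis of $L^2(\mathbb R)$ \cite{CM}. The expansion of $f\in C_c^\infty$ involves finitely many $l$ and has rapidly decreasing coefficients, so it converges in $C_c^\infty$.

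Let $\mathcal N_l$ be the von Neumann algebra generated by the Weyl operators of the $e_k(\cdot-l)$, $k\ge0$. For $I\subset\mathbb Z$ put $\mathcal N_I=\bigvee_{l\in I}\mathcal N_l$. The $\mathcal N_l$ commute with each other and generate $B(\mathcal H)$. For $-\infty\le a\le b\le\infty$,
\begin{equation}\label{sandwich}
\mathcal M(a+\epsilon,b+1-\epsilon)\subset\mathcal N_{[a,b]}\subset\mathcal M(a-\epsilon,b+1+\epsilon).
\end{equation}
The annihilation operators of the site $l=0$ are
\[
b_k=(2\kappa_k)^{-1/2}\big(\kappa_k\phi(e_k)+i\pi(e_k)\big).
\]

\begin{lemma}\label{modes}
$\|b_k\Pi_E\|\le C_E/(k+1)$.
\end{lemma}

\begin{proof}
Each $b_k\Pi_E$ is bounded, by the closed graph theorem. So we may assume $\kappa=\kappa_k\ge2E+1$. We have $e_k''+\kappa^2e_k=u'-v$, where $u=2\sqrt2\beta'\sin\kappa x$ and $v=\sqrt2\beta''\sin\kappa x$. By (P3),
\[
[H,b_k]+\kappa b_k=(2\kappa)^{-1/2}R,\qquad R=\phi(u')-\phi(v)-j(e_k).
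\]
By (\ref{Hbound}), $\pm R\le C(H+1)$ uniformly in $k$.

Take unit vectors $\Phi\in\mathcal D$ and $\Psi\in\Pi_E\mathcal H$. The function $e^{-s\kappa}\langle e^{-sH}\Phi,b_ke^{sH}\Psi\rangle$ vanishes as $s\to\infty$. Integrating its derivative gives
\[
\langle\Phi,b_k\Psi\rangle=(2\kappa)^{-1/2}\int_0^\infty e^{-s\kappa}\langle e^{-sH}\Phi,Re^{sH}\Psi\rangle\,ds .
\]
Since $\|(H+1)^{1/2}e^{-sH}\|\le1+s^{-1/2}$, the integrand is at most $C_Ee^{-s\kappa/2}(1+s^{-1/2})$ in modulus. The right side is therefore $O(\kappa^{-1})$. \qed
\end{proof}

Put $\Lambda_0=\sum_k(k+1)^{1/2}b_k^*b_k$ and $\Lambda_l=\tau_l\Lambda_0$. By the lemma,
\begin{equation}\label{Lambda}
\langle\Psi,\Lambda_l\Psi\rangle\le C_E\|\Psi\|^2,\qquad\Psi\in\Pi_E\mathcal H .
\end{equation}
Let $\mathcal H(\mathcal C)$ be the Fock space of the $b_k$. In the language of \cite{Pi}, it is the complexified space of half-densities for the class $\mathcal C$ of the product of Gaussians with variances $1/2\kappa_k$. It does not depend on $P$ or $m_0$.

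\begin{proposition}\label{chain}
Let $I\subset\mathbb Z$ be finite.

(a) $\mathcal N_I\cong B(\mathcal H(\mathcal C)^{\otimes I})$, and $\mathcal N_I'=\mathcal N_{\mathbb Z\setminus I}$.

(b) Let $u\ge1$. On $\mathcal H(\mathcal C)$, the projection $1(\Lambda_0\le u)$ has rank at most $\exp(Cu^{2/3})$, and a state with $\langle\Lambda_0\rangle\le u$ has entropy at most $Cu^{2/3}$.

(c) If a bounded net $A_i\in\mathcal N_I$ tends weakly to $0$, then $\|\Pi_EA_i\Pi_E\|\to0$.
\end{proposition}

\begin{proof}
(a) By (\ref{Lambda}), the number operator of each site is densely defined as a form. So the representation of its modes is a multiple of the Fock representation (\cite{BR}, Theorem 5.2.14). Hence $\mathcal H=\mathcal H(\mathcal C)^{\otimes I}\otimes\mathcal H'$. The algebra $\mathcal N_{\mathbb Z\setminus I}$ acts on $\mathcal H'$, and equals $B(\mathcal H')$ by irreducibility.

(b) We have
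\[
\log\mathrm{Tr}\,e^{-s\Lambda_0}=-\sum_k\log\big(1-e^{-s\sqrt{k+1}}\big)\le Cs^{-2}.
\]
Both the logarithm of the rank and the entropy are at most $su+Cs^{-2}$. Take $s=u^{-1/3}$.

(c) The projection $Q=\prod_{l\in I}1(\Lambda_l\le u)$ has finite rank in $\mathcal N_I$, so $\|QA_iQ\|\to0$. Also $\|(1-Q)\Pi_E\|^2\le C_E|I|/u$, and $u$ is arbitrary. \qed
\end{proof}

We call an operator \emph{local} if it lies in $\mathcal N_I$ for some finite $I$. By (a), this holds exactly when it commutes with $\mathcal N_l$ for all large $|l|$. Norm limits of local operators are \emph{quasilocal}. The same words are used on $\mathcal H\otimes\mathcal H$, with $\mathcal N_I\otimes\mathcal N_I$ in place of $\mathcal N_I$.

\section{Entanglement and the Split Property}\label{ent}

This section uses only (P1)--(P3) and the mass gap.

\begin{theorem}\label{split}
The algebra $\mathcal F=\mathcal N_{[1,\infty)}$ is a type I factor, and the restriction of $\omega$ to $\mathcal F$ has finite entropy. Consequently, for every $s>0$ there is a type I factor between $\mathcal M(s,\infty)$ and $\mathcal M(0,\infty)$.
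\end{theorem}

The last statement is the split property for wedges. It follows from the first by (\ref{sandwich}) and a translation, since $\epsilon$ is arbitrary.

Let $\rho_I$ be the density matrix of $\omega$ on $\mathcal N_I$, and let $S(n)$ be the entropy of $\rho_{[1,n]}$. By Proposition \ref{chain}(b) and subadditivity, $S(n)\le nS(1)<\infty$.

For $0<\eta\le\frac12$, let $r(n,\eta)$ be the least value of $\log\mathrm{rank}\,Q$ over projections $Q\in\mathcal N_{[1,n]}$ with $\omega(1-Q)\le\eta$. It is attained by a projection that commutes with $\rho_{[1,n]}$. We have
\begin{equation}\label{apriori}
r(n,\eta)\le S(n)/\eta,\qquad r(n,\eta)\le Cn(n/\eta)^{2/3}.
\end{equation}
The first bound is Markov's inequality for $-\log\rho_{[1,n]}$. For the second, use $Q=\prod_l1(\Lambda_l\le Cn/\eta)$.

Divide $\mathbb Z$ into $A=[1,n]$, the buffer $B=[1-d,0]\cup[n+1,n+d]$, and the rest $Z$. Then $\mathcal H=\mathcal H_A\otimes\mathcal H_B\otimes\mathcal H_Z$.

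\begin{lemma}\label{decouple}
(a) Let $Q\in\mathcal N_A$ be a projection of rank $D$ with $w=\omega(Q)\ge\frac12$. The reduced density matrices $\rho'$ of $\Omega'=w^{-1/2}Q\Omega$ satisfy
\[
\|\rho'_{AZ}-\rho'_A\otimes\rho_Z\|_1\le2D^2e^{-m(d-1)}.
\]

(b) If $4\exp\big(2r(n,\frac12)-m(d-1)\big)\le\eta$, then $r(n+2d,\eta)\le2r(d,\eta/8)$.
\end{lemma}

\begin{proof}
(a) Let $Y$ be a contraction on $\mathcal H_A\otimes\mathcal H_Z$. Write $QYQ=\sum_{a,b\le D}E_{ab}\otimes Y_{ab}$, with matrix units $E_{ab}$ and $\|Y_{ab}\|\le1$. Apply (\ref{cluster}) to each term and divide by $w$.

(b) Let $Q$ attain $r(n,\frac12)$, and put $D_B=e^{2r(d,\eta/8)}$. There is a projection of rank $D_B$ in $\mathcal N_B$ whose complement has probability at most $\eta/4$ in $\Omega$. It commutes with $Q$, so that probability is at most $\eta/2$ in $\Omega'$.

The matrices $\rho'_B$ and $\rho'_{AZ}$ have the same nonzero eigenvalues. Hence the largest $D_B$ eigenvalues of $\rho'_{AZ}$ have sum at least $1-\eta/2$. By (a), the largest $D_B$ eigenvalues of $\rho'_A\otimes\rho_Z$ have sum at least $1-\eta$. They involve at most $D_B$ eigenvalues of $\rho_Z$, and these must also have sum at least $1-\eta$. Finally, $\rho_Z$ and $\rho_{AB}$ have the same nonzero eigenvalues. \qed
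\end{proof}

\begin{lemma}\label{sublinear}
$S(n)=o(n)$.
\end{lemma}

\begin{proof}
The limit $s=\lim S(n)/n$ exists by subadditivity. Fix $\eta$, and let $Q$ attain $r(n,\eta)$ and commute with $\rho_A$. Then $\log D\le nS(1)/\eta$. Take $d=Kn$, with the integer $K$ so large that the bound in Lemma \ref{decouple}(a) is exponentially small in $n$.

Since $\Omega$ is pure, the mutual information of $A$ and $Z$ is
\[
I=S_A+S_Z-S_B\ge S(n)+S(n+2d)-2S(d)=2sn+o(n).
\]
Let $\Omega''$ be the normalization of $(1-Q)\Omega$; if $w=1$, omit the terms that involve it. On each of $A$, $B$ and $Z$ separately we have $\rho=w\rho'+(1-w)\rho''$. The entropy of such a mixture exceeds the average of the two entropies by an amount in $[0,\log2]$. So
\[
I\le wI'+(1-w)I''+2\log2 .
\]

The Alicki--Fannes inequality \cite{AF} says that the conditional entropy $S_{AZ}-S_Z$ changes by $O(\delta\log(D/\delta))$ between states at small trace distance $\delta$, when $A$ has dimension $D$. With Lemma \ref{decouple}(a) it gives $I'\to0$.

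Next, $(1-w)\rho''_A\le\rho_A$, so $\langle\Lambda_l\rangle\le C/(1-w)$ in $\Omega''$ for $l\in A$. Since $I''\le2S_A''$, Proposition \ref{chain}(b) gives $(1-w)I''\le Cn\eta^{1/3}$. Thus $2s\le C\eta^{1/3}$ for every $\eta$. \qed
\end{proof}

\noindent\emph{Proof of Theorem \ref{split}.}
By Lemma \ref{sublinear} we can choose $d_0$ such that $r_0=32S(d_0)$ satisfies $4e^{2r_0-m(d_0-1)}\le\frac12$. By (\ref{apriori}), $r(d_0,\frac12)\le r_0$ and $2r(d_0,\frac1{16})\le r_0$. Induction with Lemma \ref{decouple}(b) gives
\begin{equation}\label{median}
r(n,\tfrac12)\le r_0\qquad\text{for all odd multiples $n$ of $d_0$.}
\end{equation}
In the rest of the proof, $n$ is such a multiple.

Given $\eta$, let $d$ be the least multiple of $d_0$ with $4e^{2r_0-m(d-1)}\le\eta$. Then $d\le C\log(1/\eta)$. If $n>2d$, Lemma \ref{decouple}(b) gives $r(n,\eta)\le2r(d,\eta/8)$. Whether or not $n>2d$, the second bound in (\ref{apriori}) now gives $r(n,\eta)\le C\eta^{-3/4}$, uniformly in $n$.

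List the eigenvalues of $\rho_{[1,n]}$ in decreasing order. Group them in blocks, the $i$th block ending at rank $e^{r(n,2^{-i})}$. That block has weight at most $2^{1-i}$, so
\begin{equation}\label{area}
S(n)\le C+\sum_{i\ge1}2^{1-i}r(n,2^{-i})\le C'.
\end{equation}

Let $\Sigma_n\in\mathcal F\otimes\mathcal F$ exchange the two copies of $\mathcal H_{[1,n]}$, and put $\Omega_2=\Omega\otimes\Omega$. By (\ref{median}),
\[
\langle\Omega_2,\Sigma_n\Omega_2\rangle=\mathrm{Tr}\,\rho_{[1,n]}^2\ge e^{-r_0}/4 .
\]
A weak limit point $\Sigma\in\mathcal F\otimes\mathcal F$ is therefore nonzero. It is self-adjoint, and $\Sigma(A_1\otimes A_2)=(A_2\otimes A_1)\Sigma$ for all $A_1,A_2\in\mathcal F$.

The algebra $\mathcal F$ is a factor, because its center commutes with every $\mathcal N_l$. So the central element $\Sigma^2$ is a scalar, and we may rescale $\Sigma$ to be unitary. A factor whose flip automorphism is inner is of type I \cite{Sa}.

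Finally, twice the entropy of $\omega|_{\mathcal F}$ is the mutual information of $\mathcal F'$ and $\mathcal F$. By martingale convergence of relative entropy \cite{OP}, this is the limit of the mutual information of $\mathcal F'$ and $\mathcal N_{[1,n]}$. The latter is at most $2S(n)$, which is bounded by (\ref{area}). \qed

\section{Euclidean Measures and Spatial Averages}\label{FK}

This is the only place where (P4) and the single phase condition enter. Write $\bar A_R=R^{-1}\sum_{x=1}^R\tau_xA$.

\begin{proposition}\label{average}
Suppose that the theory has a single phase. For every quasilocal $A$ and every $E$,
\[
\|\Pi_E(\bar A_R-\omega(A))\Pi_E\|\to0\qquad(R\to\infty).
\]
\end{proposition}

We first record two inequalities. Let $Y$ and $\ell$ have mean zero, with $\ell+Y$ and $\ell-Y$ increasing. By the FKG and Jensen inequalities,
\[
\nu(e^{Y\pm\ell})\le\nu(e^{Y\pm\ell})\,\nu(e^{-Y\pm\ell})\le\nu(e^{\pm2\ell}).
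\]
This device is borrowed from Newman \cite{Ne}. The Schwarz inequality then gives
\begin{equation}\label{fkg}
\nu(e^Y)\le\big(\nu(e^{2\ell})\,\nu(e^{-2\ell})\big)^{1/2}.
\end{equation}

Next, let $G$ be a bounded function of the field in the slab $0\le t\le T$. It defines an operator $\hat G$ on $\mathcal H$: translate a function of the positive time field by $T$, and multiply by $G$. The multiple reflection bound (\cite{GJ}, Section 10.5) is
\begin{equation}\label{reflect}
\|\hat G\|\le\limsup_{n\to\infty}\ \nu\big(|G_1\cdots G_{2n}|\big)^{1/2n}.
\end{equation}
Here the $G_i$ are copies of $G$ in consecutive slabs, alternately reflected. It follows from $\|\hat G\psi\|^{2n}\le\langle\psi,(\hat G^*\hat G)^n\psi\rangle$, $n=2^k$, for unit vectors $\psi$ represented by bounded functions.

\medskip
\noindent\emph{Proof of Proposition \ref{average}.}
Let $V_i=e^{i\phi(f_i)}$ for $0\le i\le k$. For $\mathrm{Re}\,z_i\ge0$ put
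\[
V(z)=V_0e^{-z_1H}V_1\cdots e^{-z_kH}V_k,\qquad \zeta=z_1+\dots+z_k .
\]

\emph{Imaginary times.} Suppose that all $z_i>0$, and let $t_i=z_1+\dots+z_i$. Then $V(z)$ is the operator of the function $\exp i\sum_i\phi(t_i,f_i)$. Let $F$ be the real or imaginary part of this function, and $F_{t,x}$ its translate. For $b>0$ put
\[
G=\frac1{Rb}\sum_{x=1}^R\int_0^b\big(F_{t,x}-\nu(F)\big)\,dt ,
\]
a function in the slab of thickness $\zeta+b$. For any $\lambda>0$ we have $|G|\le\lambda^{-1}(e^{\lambda G}+e^{-\lambda G})$. So
\[
\nu\big(|G_1\cdots G_{2n}|\big)\le(2/\lambda)^{2n}\max\nu(e^Y),\qquad Y=\lambda\sum_i\pm G_i,
\]
with the maximum taken over the signs.

Write $f_i=f_i^+-f_i^-$ with nonnegative test functions $f_i^\pm$. Both functions $\sum_i\phi(t_i,f_i^++f_i^-)\pm F$ are increasing. Hence $\phi(g)\pm Y$ are increasing, for some $g\ge0$ with $\|g\|_\infty\le C\lambda/R$ and $|\mathrm{supp}\,g|\le CnR$. Here $C$ depends on $F$ and $b$ only. By (\ref{fkg}), (\ref{single}) and (\ref{reflect}),
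\[
\|\hat G\|\le\frac2\lambda\exp\big(CR\,\gamma(2C\lambda/R)\big).
\]
Letting $R\to\infty$ and then $\lambda\to\infty$ shows that $\|\hat G\|\to0$.

Between two projections $\Pi_E$, the time average changes the operator by $O(bE)$, uniformly in $R$. Since $b$ is arbitrary,
\begin{equation}\label{analytic}
e^{-E\zeta}\,\Pi_E\Big(\overline{V(z)}_R\,e^{\zeta H}-\omega(V(z))\Big)\Pi_E\to0\quad\text{in norm.}
\end{equation}

\emph{Real times.} The left side of (\ref{analytic}) is bounded by $2$ and weakly continuous for $\mathrm{Re}\,z_i\ge0$, and it is holomorphic in the interior. Take its matrix elements between arbitrary unit vectors depending on $R$. By Vitali's theorem they tend to zero in the interior. So their boundary values tend to zero weak-$*$ in $L^\infty(\mathbb R^k)$. This proves the proposition for
\begin{equation}\label{smeared}
A=\int u(t_0,\dots,t_k)\,\alpha_{t_0}(V_0)\cdots\alpha_{t_k}(V_k)\,dt,\qquad u\in L^1:
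\end{equation}
fix $t_0$, integrate over the time differences, and use dominated convergence in $t_0$.

\emph{General $A$.} Fix a bounded interval $I$. The operators (\ref{smeared}) with $|t_i|<1$ and $\mathrm{supp}\,f_i\subset I$ span a $*$-algebra inside a single $\mathcal N_J$, with $J$ finite. An operator $B$ in its commutant commutes with $\alpha_t(\phi(f))$ for $|t|<1$ and $\mathrm{supp}\,f\subset I$. Differentiating in $t$ gives $\langle\pi(f)\Phi,B\Psi\rangle=\langle\Phi,B\pi(f)\Psi\rangle$ on the core $\mathcal D$. So $B$ commutes with $\pi(f)$ too.

Thus the weak closure of this $*$-algebra contains $\mathcal M(I)$. Kaplansky's density theorem and Proposition \ref{chain}(c) extend the result to $\mathcal M(I)$, because $\Pi_E$ commutes with translations. It passes to norm limits. \qed

\section{Sewing, Particles, and Scattering}\label{sew}

\begin{theorem}\label{main}
Suppose that the theory is massive and has a single phase.

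(a) The spectrum of $M$ in $(0,2m)$ consists of isolated eigenvalues of finite multiplicity. In particular $m$ is such an eigenvalue.

(b) For $E<3m$, the space $\Pi_E\mathcal H$ is contained in the closed span of the eigenvectors of $M$ and the outgoing two-particle Haag--Ruelle states of the particles in (a). The same holds with incoming states. Hence the two-particle scattering operator is unitary below energy $3m$.
\end{theorem}

The proof has four parts. The first constructs the operator that sews two copies of the line crosswise. The second shows that this operator divides certain states into two pieces, neither of which is the vacuum, and nearly conserves their energy. The third and fourth parts deduce (a) and (b).

\subsection{Part 1. The sewing operator}

On $\mathcal H\otimes\mathcal H$ put $H_1=H\otimes1$ and $H_2=1\otimes H$. Translations act diagonally.

\begin{lemma}\label{X}
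For each $\delta>0$ there are a unitary $X$ on $\mathcal H\otimes\mathcal H$ and a number $w$ such that:

(i) $X\in\mathcal M(-w,\infty)\otimes\mathcal M(-w,\infty)$, and $X(A_1\otimes A_2)X^*=A_2\otimes A_1$ for $A_1,A_2\in\mathcal M(w,\infty)$;

(ii) $\|X\Omega_2-\Omega_2\|\le\delta$;

(iii) $X^*\alpha_t(X)$ is local for every $t$, and $X^*YX$ is quasilocal if $Y$ is.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the unitary flip of $\mathcal F\otimes\mathcal F$ from Section \ref{ent}. By irreducibility and Kaplansky's theorem, local unitaries are strongly dense in the unitary group. Choose a local unitary $V$ with $\|V\Sigma\Omega_2-\Omega_2\|\le\delta$, and put $X=V\Sigma$. Then (i) and (ii) hold, and conjugation by $X^*$ preserves locality.

By (P2), $X$ and $\alpha_t(X)$ both commute with $\mathcal N_l\otimes\mathcal N_l$ for $l\ll0$, and both flip it for $l\gg0$. So $X^*\alpha_t(X)$ is local. \qed
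\end{proof}

\subsection{Part 2. Splitting a centered sequence}

A sequence of unit vectors $\Psi_n\in\Pi_E\mathcal H$ is \emph{centered} if, for each $y$, the spectral measures of $\log\Delta_y$ in the $\Psi_n$ are tight. Given $\delta$ and $X$ as above, put
\[
\Phi_{n,x}=\tau_x(X)(\Psi_n\otimes\Omega).
\]
For nonnegative numbers $a_{n,x}$ we write
\[
\mathrm{Av}\,a_{n,x}=\limsup_{R\to\infty}\ \limsup_{n\to\infty}\ \frac1R\sum_{x=1}^Ra_{n,x}.
\]
If $Y$ is quasilocal on $\mathcal H\otimes\mathcal H$, then $(\mathrm{id}\otimes\omega)(Y^*Y)$ is quasilocal on $\mathcal H$. Proposition \ref{average} therefore gives
\begin{equation}\label{av}
\sup_n\Big|\frac1R\sum_{x=1}^R\|\tau_x(Y)(\Psi_n\otimes\Omega)\|^2-\|Y\Omega_2\|^2\Big|\to0\qquad(R\to\infty).
\end{equation}

\begin{proposition}\label{two}
Let $\Psi_n\in\Pi_E\mathcal H$ be centered and converge weakly to $0$. Let $E'>E$, and let $Q$ be the spectral projection for
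\[
H_1\ge m,\qquad H_2\ge m,\qquad H_1+H_2\le E'.
\]
Then $\mathrm{Av}\,\|(1-Q)\Phi_{n,x}\|^2\le C\delta$, where $C$ depends only on $E$ and $E'$.
\end{proposition}

\begin{proof}
For $\psi\in\mathcal H$, let $\langle\psi|_1$ and $\langle\psi|_2$ denote the partial inner products from $\mathcal H\otimes\mathcal H$ to $\mathcal H$. Fix $x$, write $X_x=\tau_xX$, and define
\[
L_i\Psi=\langle\Omega|_iX_x(\Psi\otimes\Omega),\qquad k_i\psi=\langle\psi|_iX_x\Omega_2 .
\]
The $L_i$ are contractions. The antilinear maps $k_i$ are Hilbert--Schmidt, because $X_x\Omega_2$ is a vector of $\mathcal H\otimes\mathcal H$.

For $A\in\mathcal M(x+w,\infty)$, Lemma \ref{X}(i) gives
\[
L_2A\Omega=\langle\Omega|_2(1\otimes A)X_x\Omega_2=k_2A^*\Omega .
\]
So $L_2=k_2J\Delta_{x+w}^{1/2}$ on the domain of $\Delta_{x+w}^{1/2}$, where $J$ is the modular conjugation. It follows that $L_2\,1(|\log\Delta_{x+w}|\le c)$ is compact for every $c$. Since $\Psi_n$ is centered and weakly null, $L_2\Psi_n\to0$.

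Similarly, for $A\in\mathcal M(x-w,\infty)'$,
\[
L_1A\Omega=\langle\Omega|_1(A\otimes1)X_x\Omega_2=k_1A^*\Omega .
\]
The modular operator of this algebra is $\Delta_{x-w}^{-1}$, so $L_1\Psi_n\to0$. By the mass gap, the parts of $\Phi_{n,x}$ with $H_1<m$ or $H_2<m$ tend to zero for each $x$.

It remains to bound the part with $H_1+H_2>E'$. Choose a Schwartz function $f(s)=\int\hat f(t)e^{its}dt$ with $0\le f\le1$, equal to $1$ on $[0,E]$ and to $0$ on $[E',\infty)$. Put $W_t=X^*\alpha_t(X)$. We have
\[
\langle\Phi_{n,x},e^{it(H_1+H_2)}\Phi_{n,x}\rangle=\langle\Psi_n\otimes\Omega,\tau_x(W_t)(e^{itH}\Psi_n\otimes\Omega)\rangle .
\]
Since $f(H)\Psi_n=\Psi_n$, this gives
\[
1-\langle\Phi_{n,x},f(H_1+H_2)\Phi_{n,x}\rangle\le\int|\hat f(t)|\,\|\tau_x(W_t^*-1)(\Psi_n\otimes\Omega)\|\,dt .
\]
The left side bounds the probability that $H_1+H_2>E'$. By Lemma \ref{X}, $W_t$ is local and $\|(W_t^*-1)\Omega_2\|\le2\delta$. Average over $x$, and use the Schwarz inequality, (\ref{av}) and dominated convergence. The result is at most $2\delta\|\hat f\|_1$. \qed
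\end{proof}

\subsection{Part 3. The spectrum below $2m$}

Suppose that for some $m_1<2m$ the spectral subspace $\{M\le m_1\}$ of $\mathcal G$ contains an infinite orthonormal sequence $\xi_n$. Choose $m_1<E<E'<2m$. Let $g\in C_c^\infty(\mathbb R)$ have $L^2$ norm one, with $m_1\cosh\theta\le E$ on its support.

In the representation (\ref{rapidity}), the vectors $\Psi_n=g\otimes\xi_n$ lie in $\Pi_E\mathcal H$ and are weakly null. They are centered, because
\[
\|(\log\Delta_y)\Psi_n\|=2\pi\|\partial_\theta(e^{iyM\sinh\theta}\Psi_n)\|\le2\pi(\|g'\|+|y|E).
\]
But $Q=0$ when $E'<2m$. So Proposition \ref{two} says that $1\le C\delta$ for every $\delta$, which is absurd. The subspace is thus finite dimensional. Since $m$ belongs to the spectrum of $M$, this proves (a).

\subsection{Part 4. Completeness below $3m$}

We use the creation operators of Appendix A, and write $B(y)=\tau_yB$.

Suppose that (b) fails. Then there is a unit vector $\Psi\in\Pi_E\mathcal H$ orthogonal to the eigenvectors of $M$ and to the outgoing two-particle states. Fix $E<E'<3m$. By (a), there are finitely many masses $m_i\le E'-m$.

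In (\ref{rapidity}) we may replace $\theta$ by $p=M\sinh\theta$, so that $\Omega^\perp=L^2(dp;\mathcal G)$. The orthogonality conditions are preserved by bounded functions of $H$ and $\mathsf P$. So we may assume that $\|\Psi(p)\|$ is bounded, and that the mass support of $\Psi$ is disjoint from the thresholds $m_i+m_{i'}$.

By Wiener's theorem there are $s_n\to+\infty$ such that $e^{-is_nM}\to0$ weakly on the continuous subspace of $\mathcal G$. Put $\Psi_n=e^{-is_nM}\Psi$. This sequence is weakly null. It is centered, because $M$ commutes with every $\Delta_y$.

By (A2), there are finitely many creation operators $B_a$ with
\begin{equation}\label{frame}
\sum_a\int|\langle B_a(y)\Omega,\psi\rangle|^2dy\ \ge\ \|(\Pi_{E'-m}-\Pi_0)\psi\|^2,\qquad\psi\in\mathcal H .
\end{equation}
We take their energy-momentum transfers so small that two further conditions hold. First, $B_a^*\Pi_E\mathcal H\subset\Pi_{E'-m}\mathcal H$. Second, whenever the sum of the transfers of $B_a$ and $B_b$ meets the spectral support of $\Psi$, their velocity intervals are disjoint. This is possible because two particles with equal velocities have total mass at a threshold.

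The next two lemmas contradict each other. They concern
\[
d_n=\sum_a\int\|B_a(y)^*\Psi_n\|^2dy .
\]

\begin{lemma}\label{respond}
$d_n$ does not tend to $0$.
\end{lemma}

\begin{proof}
Suppose that it does. Let $T\psi=(\langle B_a(y)\Omega,\psi\rangle)_{a,y}$. By (A2), $T$ is bounded from $\mathcal H$ to a sum of copies of $L^2(dy)$. By (\ref{frame}), $\|Q\Phi_{n,x}\|\le\|(T\otimes1)\Phi_{n,x}\|$. We estimate the right side in three ranges of $y$. Pointwise,
\[
\|\langle B_a(y)\Omega|_1\Phi_{n,x}\|\le\|X_x^*(B_a(y)^*\otimes1)X_x(\Psi_n\otimes\Omega)\| .
\]

For $y<x-w$, the operator on the right is $B_a(y)^*\otimes1$. For $y>x+w$ it is $1\otimes B_a(y)^*$, which annihilates $\Psi_n\otimes\Omega$. Both statements hold up to an error that decreases rapidly in $|y-x|$, by (A1) and Lemma \ref{X}(i). So for large $L$, independent of $n$ and $x$, the range $|y-x|>L$ contributes at most $d_n^{1/2}+\delta$ to the norm.

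For the remaining range, let $T_L$ be the part of $T$ with $|y|\le L$, and put
\[
N=\sum_a\int_{-L}^LB_a(y)B_a(y)^*\,dy .
\]
Then $N$ is quasilocal, $N\Omega=0$ and $T_L^*T_L\le N$. Let $\chi(s)=\min(1,s/\delta^2)$. Then $\|T_L(1-\chi(N))\|\le\delta$. So the range $|y-x|\le L$ contributes at most
\[
\delta+\|T\|\,\|\tau_x(Y)(\Psi_n\otimes\Omega)\|,\qquad Y=X^*(\chi(N)\otimes1)X .
\]
The operator $Y$ is quasilocal. Since $\chi(N)\Omega=0$, we have $\|Y\Omega_2\|\le\delta$.

By (\ref{av}), $\mathrm{Av}\|Q\Phi_{n,x}\|^2\le C\delta^2$, with $C$ independent of $\delta$. Adding Proposition \ref{two} gives $1\le C(\delta+\delta^2)$ for every $\delta$, which is absurd. \qed
\end{proof}

\begin{lemma}\label{silent}
$d_n\to0$.
\end{lemma}

\begin{proof}
The vector $B_a(y_1)^*\Psi_n$ has energy at most $E'-m$. It is orthogonal to $\Omega$, because $B_a(y_1)\Omega$ is an eigenvector of $M$. By (\ref{frame}) it suffices to show, for each $a$ and $b$, that
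\[
F_n(y_1,y_2)=\langle B_a(y_1)B_b(y_2)\Omega,\Psi_n\rangle
\]
tends to $0$ in $L^2(\mathbb R^2)$. This function vanishes unless the two velocity intervals are disjoint. Let $\sigma$ be the sign of $v_b-v_a$ on these intervals, and put $r=\sigma(y_2-y_1)$.

For any vector $e$, Plancherel's theorem gives
\begin{equation}\label{planch}
\int|\langle U(0,y)e,\Psi_n\rangle|^2dy=2\pi\int|\langle e(p),e^{-is_nM}\Psi(p)\rangle|^2dp\le C\|e\|^2 .
\end{equation}
By dominated convergence, the middle expression tends to $0$ as $n\to\infty$. Taking $e=B_aB_b(\sigma r)\Omega$ and integrating over $r$, we find that $F_n\to0$ in $L^2(|r|\le L)$ for each $L$.

On $r>L$, replace $B_a(y_1)B_b(y_2)\Omega$ by the corresponding outgoing state. On $r<-L$, replace it by the incoming state. By (A3) and (\ref{planch}), this changes $F_n$ by $O(L^{-1})$ in $L^2$, uniformly in $n$.

The outgoing amplitude is zero, by the choice of $\Psi$. By (A3), the incoming amplitude has the form
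\[
\int e^{i(p_1y_1+p_2y_2-s_nM(p_1,p_2))}\,\zeta(p_1,p_2)\,dp_1dp_2,\qquad\zeta\in L^2,
\]
where $M(p_1,p_2)$ is the invariant mass of the pair. The function $(\partial_{p_2}-\partial_{p_1})M$ is a positive multiple of $v_b-v_a$, so it has sign $\sigma$ near the compact support of $\zeta$.

For smooth $\zeta$, integration by parts shows that the $L^2$ norm of this amplitude on $\{r<0\}$ tends to $0$ as $s_n\to+\infty$. By density, the same holds for the given $\zeta$. Hence $\limsup\|F_n\|=O(L^{-1})$ for every $L$. \qed
\end{proof}

This contradiction proves (b) for outgoing states. For incoming states, take $s_n\to-\infty$. The operator $M$ has continuous spectrum on two-particle states. So below energy $3m$ the incoming and outgoing two-particle spaces both equal the continuous subspace of $M$, and the scattering operator is unitary there. The proof of Theorem \ref{main} is complete.

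\begin{corollary}
Let $P=\lambda\phi^4+\mu\phi^2-h\phi$ with $\lambda>0$, and suppose that $h\ne0$ or $\mu>\mu_c$. Then the conclusions of Theorems \ref{split} and \ref{main} hold. Moreover there are $Z>0$ and $m'>m$ such that the truncated Euclidean two-point function equals
\[
\frac Z{2\pi}K_0(m|z|)+O(e^{-m'|z|}),\qquad|z|\to\infty .
\]
\end{corollary}

\begin{proof}
The hypotheses hold by Remark \ref{examples}(b). By \cite{Si2}, the exponential decay rate of the truncated two-point function is exactly $m$. So $m$ lies in the support of its K\"all\'en--Lehmann measure. By Theorem \ref{main}(a) it is an isolated point of that support, hence an atom. \qed
\end{proof}

\begin{remark}
The single phase condition is not expected to be removable from Theorem \ref{main}. In a phase with broken symmetry, the spectrum may begin with a kink--antikink continuum. The region between the kinks is filled with the other vacuum, and Proposition \ref{average} then fails.
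\end{remark}

\section{Appendix A: Creation Operators}

Here we assume Theorem \ref{main}(a) and collect what is needed from Haag--Ruelle theory \cite{Ar,DyG}.

Conjugation by $\Delta_0^{is}$ preserves locality, uniformly for bounded $s$. Indeed, a local operator lies in some $\mathcal M(-c,\infty)\cap\mathcal M(c,\infty)'$. By Borchers' theorem and (P2), its conjugate lies in an algebra of the same form, and so commutes with all distant $\mathcal N_l$. Hence
\[
A_u=\int u(s)\Delta_0^{is}A\Delta_0^{-is}ds
\]
is local whenever $A$ is local and $u\in C_c^\infty$.

A \emph{creation operator} is an operator $B=\int h(t,x)\,\alpha_t\tau_x(A_u)\,dt\,dx$, where $h$ is a complex Schwartz function. Its Fourier transform must be supported in a small ball, the \emph{transfer} of $B$, which meets the joint spectrum of $(H,\mathsf P)$ only in one hyperboloid, of mass $m_B\in(0,2m)$. The \emph{velocity interval} of $B$ is the set of values $p/\sqrt{p^2+m_B^2}$ for the momenta $p$ in that ball.

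\medskip
(A1) $B$ is within $O(c^{-q})$ of $\mathcal M(-c,c)$ for every $q$. It shifts spectral supports by its transfer. In particular $B^*\Omega=0$ and $MB\Omega=m_BB\Omega$.

\medskip
(A2) The operator $\int|B(y)\Omega\rangle\langle B(y)\Omega|\,dy$ is bounded. For $E''<2m$, some finite sum of such operators, with arbitrarily small transfers, dominates $\Pi_{E''}-\Pi_0$.

To see this, use (\ref{rapidity}). On a given hyperboloid, the wave function of $A_u\Omega$ is a convolution of that of $A\Omega$ with a test function, so it is continuous in $\theta$. The vectors $A\Omega$ are dense. Hence, as $A$ and $u$ vary, the values at any fixed $\theta$ span the finite dimensional multiplicity space. If $b(p)$ is the wave function of $B\Omega$, the operator in question is multiplication by $2\pi|b(p)\rangle\langle b(p)|$. The claim follows by continuity and compactness.

\medskip
(A3) Suppose that $B_1,B_2$ have disjoint velocity intervals. Let $\sigma$ be the sign of $v_2-v_1$, and put $r=\sigma(y_2-y_1)$. Let $\Psi^\pm(y_1,y_2)$ be the outgoing and incoming scattering states of $B_1(y_1)\Omega$ and $B_2(y_2)\Omega$. By the Haag--Ruelle theorem, they have the scalar products and the translation law of symmetric tensor products. Moreover, for every $q$,
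\[
\|B_1(y_1)B_2(y_2)\Omega-\Psi^\pm(y_1,y_2)\|\le C_q(1+|r|)^{-q}\qquad\text{if }\pm r\ge0 .
\]

This bound comes from the usual Cook argument. Let $g_i(t,x)$ be a positive energy Klein--Gordon wave of mass $m_{B_i}$, whose Fourier transform at $t=0$ is smooth, equals $1$ on the momenta of the transfer, and vanishes slightly outside. Put
\[
B_{i,t}=\int g_i(t,x)\,\alpha_t\tau_{x+y_i}(B_i)\,dx .
\]
Then $B_{i,0}=B_i(y_i)$ and $\dot B_{i,t}\Omega=0$, and $\Psi^\pm=\lim_{t\to\pm\infty}B_{1,t}B_{2,t}\Omega$. The time derivative of $B_{1,t}B_{2,t}\Omega$ is $[\dot B_{1,t},B_{2,t}]\Omega$.

When $t$ and $r$ have the same sign, the two waves are concentrated at distance at least $|r|+c|t|$ from each other, with $c>0$, up to rapidly decreasing tails. By (A1), the commutator is $O((1+|r|+|t|)^{-q-1})$. Integrating over $t$ gives the bound.

\begin{thebibliography}{99}
\bibitem{AF} Alicki, R., Fannes, M.: Continuity of quantum conditional information. J. Phys. A \textbf{37}, L55 (2004)
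\bibitem{Ar} Araki, H.: \emph{Mathematical Theory of Quantum Fields}. Oxford University Press, 1999
\bibitem{Bo} Borchers, H.-J.: The CPT-theorem in two-dimensional theories of local observables. Commun. Math. Phys. \textbf{143}, 315 (1992)
\bibitem{BH} Brand\~ao, F., Horodecki, M.: Exponential decay of correlations implies area law. Commun. Math. Phys. \textbf{333}, 761 (2015)
\bibitem{BR} Bratteli, O., Robinson, D.: \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed. Springer, 1997
\bibitem{CIV} Campanino, M., Ioffe, D., Velenik, Y.: Ornstein--Zernike theory for finite range Ising models above $T_c$. Probab. Theory Relat. Fields \textbf{125}, 305 (2003)
\bibitem{Cho} Cho, J.: Realistic area-law bound on entanglement from exponentially decaying correlations. Phys. Rev. X \textbf{8}, 031009 (2018)
\bibitem{CM} Coifman, R., Meyer, Y.: Remarques sur l'analyse de Fourier \`a fen\^etre. C. R. Acad. Sci. Paris \textbf{312}, 259 (1991)
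\bibitem{CD} Combescure, M., Dunlop, F.: Three-body asymptotic completeness for $P(\Phi)_2$ models. Commun. Math. Phys. \textbf{85}, 381 (1982)
\bibitem{DL} D'Antoni, C., Longo, R.: Interpolation by type I factors and the flip automorphism. J. Funct. Anal. \textbf{51}, 361 (1983)
\bibitem{DG} Derezi\'nski, J., G\'erard, C.: Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians. Commun. Math. Phys. \textbf{213}, 39 (2000)
\bibitem{DyG} Dybalski, W., G\'erard, C.: Towards asymptotic completeness of two-particle scattering in local relativistic QFT. Commun. Math. Phys. \textbf{326}, 81 (2014)
\bibitem{En} Enss, V.: Asymptotic completeness for quantum mechanical potential scattering I. Commun. Math. Phys. \textbf{61}, 285 (1978)
\bibitem{Fre} Fredenhagen, K.: A remark on the cluster theorem. Commun. Math. Phys. \textbf{97}, 461 (1985)
\bibitem{Fr} Fr\"ohlich, J.: New super-selection sectors (``soliton-states'') in two dimensional Bose quantum field models. Commun. Math. Phys. \textbf{47}, 269 (1976)
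\bibitem{FS} Fr\"ohlich, J., Simon, B.: Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality. Ann. Math. \textbf{105}, 493 (1977)
\bibitem{GJ1} Glimm, J., Jaffe, A.: The $\lambda(\phi^4)_2$ quantum field theory without cutoffs II, III, IV. Ann. Math. \textbf{91}, 362 (1970); Acta Math. \textbf{125}, 203 (1970); J. Math. Phys. \textbf{13}, 1568 (1972)
\bibitem{GJ2} Glimm, J., Jaffe, A.: $\phi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents. Phys. Rev. D \textbf{10}, 536 (1974)
\bibitem{GJ} Glimm, J., Jaffe, A.: \emph{Quantum Physics}, 2nd ed. Springer, 1987
\bibitem{GJS} Glimm, J., Jaffe, A., Spencer, T.: The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model. Ann. Math. \textbf{100}, 585 (1974)
\bibitem{GRS1} Guerra, F., Rosen, L., Simon, B.: The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. Ann. Math. \textbf{101}, 111 (1975)
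\bibitem{GRS2} Guerra, F., Rosen, L., Simon, B.: Correlation inequalities and the mass gap in $P(\phi)_2$ III. Commun. Math. Phys. \textbf{41}, 19 (1975)
\bibitem{HS} Haag, R., Swieca, J.A.: When does a quantum field theory describe particles? Commun. Math. Phys. \textbf{1}, 308 (1965)
\bibitem{Ha} Hastings, M.: An area law for one-dimensional quantum systems. J. Stat. Mech. P08024 (2007)
\bibitem{Le} Lechner, G.: Construction of quantum field theories with factorizing S-matrices. Commun. Math. Phys. \textbf{277}, 821 (2008)
\bibitem{Ma} Matsui, T.: Boundedness of entanglement entropy and split property of quantum spin chains. Rev. Math. Phys. \textbf{25}, 1350017 (2013)
\bibitem{Mu} M\"uger, M.: Superselection structure of massive quantum field theories in $1+1$ dimensions. Rev. Math. Phys. \textbf{10}, 1147 (1998)
\bibitem{Ne} Newman, C.: Normal fluctuations and the FKG inequalities. Commun. Math. Phys. \textbf{74}, 119 (1980)
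\bibitem{OP} Ohya, M., Petz, D.: \emph{Quantum Entropy and Its Use}. Springer, 1993
\bibitem{Pi} Pickrell, D.: $P(\phi)_2$ quantum field theories and Segal's axioms. Commun. Math. Phys. \textbf{280}, 403 (2008)
\bibitem{Ro} Rosen, L.: The $(\phi^{2n})_2$ quantum field theory: higher order estimates. Comm. Pure Appl. Math. \textbf{24}, 417 (1971)
\bibitem{Sa} Sakai, S.: Automorphisms and tensor products of operator algebras. Amer. J. Math. \textbf{97}, 889 (1975)
\bibitem{Sch} Schlingemann, D.: Construction of kink sectors for two-dimensional quantum field theory models: an algebraic approach. Rev. Math. Phys. \textbf{10}, 851 (1998)
\bibitem{Si2} Simon, B.: Correlation inequalities and the mass gap in $P(\phi)_2$ I. Commun. Math. Phys. \textbf{31}, 127 (1973)
\bibitem{Si1} Simon, B.: \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974
\bibitem{Sp} Spencer, T.: Perturbation of the $P(\phi)_2$ quantum field Hamiltonian. J. Math. Phys. \textbf{14}, 823 (1973)
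\bibitem{SZ} Spencer, T., Zirilli, F.: Scattering states and bound states in $\lambda P(\phi)_2$. Commun. Math. Phys. \textbf{49}, 1 (1976)
\end{thebibliography}

\end{document}
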